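\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\lcm}{lcm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Double zeta values and irrationality of Kontsevich's star product on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kontsevich's quantization formula is irrational already in dimension two. More precisely, no number field contains the coefficients of the star products of all brackets $\{x,y\}=1+\lambda x^{a+1}y+\mu x^{b+2}$ with integer parameters. We show that the field generated by these coefficients up to order~$N$ contains every double zeta value of even weight $k\leq N$, divided by~$\pi^k$. We then prove that its degree is at least $N^{1/4-o(1)}$. No conjecture on multiple zeta values is used.
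\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rationality of Kontsevich's formula}

Kontsevich~\cite{kontsevich} attaches to every Poisson bracket on~$\R^d$ an associative product
$$f\star g=fg+\frac{\hbar}{2}\{f,g\}+\cdots .$$
It is a sum of bidifferential operators indexed by graphs, each multiplied by a real number, the weight of the graph. Throughout this article the weights are those defined by Kontsevich's original harmonic angle. Felder and Willwacher asked whether all weights are rational and, failing that, whether the star product itself is rational~\cite[Questions 1 and 3]{felderwillwacher}. The following results bear on these questions.
\begin{enumerate}[--]
\item For linear brackets the star product is rational, see~\cite{felderwillwacher}.
\item Felder and Willwacher~\cite{felderwillwacher} found a graph whose weight is rational if and only if $\zeta(3)^2/\pi^6$ is.
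\item Banks, Panzer and Pym~\cite{bpp} expressed all weights in terms of multiple zeta values divided by powers of~$\pi$. The weights are rational up to order~$\hbar^5$, and $\zeta(3)^2/\pi^6$ occurs at order~$\hbar^6$ for the bracket $\{x,y\}=xy$.
\end{enumerate}
The last two results point to a negative answer, but only conditionally, since the irrationality of $\zeta(3)^2/\pi^6$ is a conjecture.

We study the problem on the plane, the smallest space with a non-zero Poisson bracket. Irrationality of the universal formula would not settle this case, because the operators of different graphs satisfy many relations that are special to dimension two. Our main result is the following.

\begin{thm}\label{thm: main}
Let $F\subset\C$ be a number field. There are integers $a,b\geq 0$ and $\lambda,\mu\in\Z$ such that, for the bracket
\begin{equation}\label{eq: bracket}
\{x,y\}=1+\lambda\,x^{a+1}y+\mu\,x^{b+2},
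\end{equation}
the coefficient of $\hbar^{a+b+3}$ in $(y^{a+b+1}\star y)(0,0)$ does not belong to~$F$.
\end{thm}

In particular, both questions above have a negative answer. The brackets~\eqref{eq: bracket} are symplectic near the origin, so the phenomenon is not caused by singularities of the Poisson structure.

\subsection{Double zeta values}

The coefficient in Theorem~\ref{thm: main} is a polynomial in $\lambda$ and~$\mu$. Let $\kappa_{a,b}$ be its coefficient of~$\lambda\mu$, and put
$$K_N=\Q(\kappa_{a,b}\;:\;a+b+3\leq N)\subset\R .$$
We compare this field with the one generated by the double zeta values
$$\zeta(j,l)=\sum_{m>n\geq 1}\frac{1}{m^jn^l}\qquad(j\geq 2,\ l\geq 1).$$
The \emph{weight} of $\zeta(j,l)$ is $j+l$, and the corresponding \emph{normalized} value is $\zeta(j,l)/\pi^{j+l}$. Let $F_N$ be the field generated by the normalized double zeta values of even weight at most~$N$.

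\begin{thm}\label{thm: generation}
For every $N$ we have $F_N\subset K_N$.
\end{thm}

\begin{thm}\label{thm: degree}
There is an absolute constant $c_0>0$ such that, for all large~$N$,
$$[F_N:\Q]\geq c_0\,\frac{N^{1/4}}{(\log N)^{5/4}}\,.$$
\end{thm}

The degree may of course be infinite. By polynomial interpolation, $\kappa_{a,b}$ is a rational linear combination of the coefficients in Theorem~\ref{thm: main} for integer values of $\lambda$ and~$\mu$. Hence Theorems~\ref{thm: generation} and~\ref{thm: degree} imply Theorem~\ref{thm: main}.

Only two graphs contribute to~$\kappa_{a,b}$, which makes it possible to prove Theorem~\ref{thm: generation} by an explicit computation. For Theorem~\ref{thm: degree} we use the box principle to construct a very small non-zero combination of Hurwitz zeta functions and powers of the cotangent. Its squared norm on a vertical line is a positive linear form in double zeta values and powers of~$\pi$. If $F_N$ had small degree, this would contradict a transcendence measure for~$\pi$.

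\subsection{Related work and open questions}

The closest earlier computations are those of~\cite{felderwillwacher} and~\cite{bpp}. For the logarithmic variant of Kontsevich's formula, Ritland~\cite{ritland} proved that the weights span all normalized multiple zeta values. M.~Felder~\cite{mfelder} showed that the Alekseev--Torossian associator is irrational, assuming a conjecture on multiple zeta values.

The proof of Theorem~\ref{thm: degree} owes two ideas to Fischler's work on odd zeta values~\cite{fischler}: non-explicit linear forms, and denominators of size $e^{O(n\log s)}$ rather than $e^{sn}$ in weight~$s$. The use of binomial polynomials to control denominators goes back to Feldman~\cite{feldman}. Positivity takes the place of a zero estimate, as it does in the method of Hankel determinants~\cite{zudilin}; see~\cite{flsz} for a recent application of Hankel determinants to odd zeta values.

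Our argument does not tell which coefficient is irrational, and it proves no transcendence. It does not decide whether the single bracket $\{x,y\}=xy$ has an irrational star product. It also leaves open the irrationality of the Alekseev--Torossian associator.

\subsection{Contents}

In \S\ref{sec: formula} we recall Kontsevich's formula and write $\kappa_{a,b}$ as an integral over two points of the upper half-plane. In \S\ref{sec: cotangent} we reduce it to iterated integrals of the cotangent. We evaluate these in \S\ref{sec: double zeta} and prove Theorem~\ref{thm: generation}. Theorem~\ref{thm: degree} is proved in \S\ref{sec: degree}, which does not involve the star product.

\section{Kontsevich's formula on the plane}\label{sec: formula}

We fix our conventions and identify the graphs that contribute to~$\kappa_{a,b}$.

\subsection{The definition}

Let $\HH$ be the upper half-plane. For $z\in\HH$ and $w\in\HH\cup\R$ with $w\neq z$, put
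$$\omega(z,w)=\frac{1}{2\pi}\,d\arg\frac{w-z}{w-\bar z}=\frac{1}{2\pi}\big(d\arg(z-w)+d\arg(z-\bar w)\big).$$
In dimension two, a graph of order~$n$ may be described by two maps $\xi,\eta:\{1,\ldots,n\}\to\{1,\ldots,n,L,R\}$ without fixed points. They record where the vertex~$i$ sends its derivatives $\partial_x$ and~$\partial_y$. With $z_L=0$ and $z_R=1$, the weight is the absolutely convergent integral
$$W(\xi,\eta)=\int\ \bigwedge_{i=1}^n\omega(z_i,z_{\xi(i)})\wedge\omega(z_i,z_{\eta(i)})$$
over distinct points $z_1,\ldots,z_n\in\HH$. For the bracket $\{x,y\}=\varphi$, put $\varphi_1=\cdots=\varphi_n=\varphi$, $\varphi_L=f$ and $\varphi_R=g$. Kontsevich's formula~\cite[\S 2]{kontsevich} then reads
\begin{equation}\label{eq: star}
f\star g=\sum_{n\geq 0}\frac{\hbar^n}{n!}\sum_{\xi,\eta}W(\xi,\eta)\prod_{v\in\{1,\ldots,n,L,R\}}\partial_x^{|\xi^{-1}(v)|}\partial_y^{|\eta^{-1}(v)|}\varphi_v\,,
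\end{equation}
up to a rational rescaling of~$\hbar$ that does not affect our statements.

\subsection{Vertices without incoming edges}

The following formula is classical. We include a proof to fix the signs.

\begin{lem}\label{lem: wedge}
For $z\in\HH$ and $w\in\HH\cup\{0\}$ with $w\neq z$, we have
$$\int_{v\in\HH}\omega(v,z)\wedge\omega(v,w)=h(z,w),\qquad\text{where}\quad h(z,w)=\frac{\arg(z-\bar w)}{\pi}-\frac12\,.$$
\end{lem}

\begin{proof}
Put $q_z(v)=(v-z)(v-\bar z)$, so that $2\pi\omega(v,z)=d\arg q_z$. Taking the real part of $d\log q_z\wedge d\log q_w=0$ gives
$$4\pi^2\,\omega(v,z)\wedge\omega(v,w)=d\big(\log|q_z|\;d\log|q_w/q_z|\big).$$
In Stokes's formula, small circles around $z$ and~$w$ and a large semicircle contribute nothing in the limit. The real axis contributes
$$2\Re\int_\R\log(v-\bar z)\left(\frac1{v-w}+\frac1{v-\bar w}-\frac1{v-z}-\frac1{v-\bar z}\right)dv ,$$
with a principal value if $w=0$. By the residue theorem this equals $4\pi\big(\frac\pi2-\arg(w-\bar z)\big)=4\pi^2h(z,w)$.
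\end{proof}

From now on, for $z,w\in\HH$ we write $\alpha=\arg(z)/\pi$, $\beta=\arg(w)/\pi$ and $h=h(z,w)$. We have
\begin{equation}\label{eq: basic}
h(w,z)=-h,\qquad h(z,0)=\alpha-\half,\qquad \omega(z,0)=d\alpha,\qquad \omega(z,w)-\omega(w,z)=dh .
\end{equation}

\subsection{The coefficients $\kappa_{a,b}$}

For a polynomial $Q(\alpha,\beta)$ we put
$$I(Q)=\int_{\HH^2}Q(\alpha,\beta)\,h\;\omega(z,w)\wedge\omega(w,z)\wedge\big(\omega(z,1)\wedge d\beta+d\alpha\wedge\omega(w,1)\big).$$

\begin{prop}\label{prop: two graphs}
We have
$$\kappa_{a,b}=(a+1)(b+1)(b+2)\,(a+b+1)!\;I\big((\alpha-\half)^a(\beta-\half)^b\big).$$
Thus $I(Q)\in K_N$ for every $Q\in\Q[\alpha,\beta]$ of degree at most $N-3$.
\end{prop}

\begin{proof}
Let $n=a+b+3$, and consider a non-zero contribution of~\eqref{eq: star} to~$\kappa_{a,b}$. One vertex~$z$ carries $x^{a+1}y$ and one vertex~$w$ carries~$x^{b+2}$. The other $n-2$ vertices carry the constant~$1$ and receive no edge. Since we evaluate at the origin, each factor $x$ or~$y$ is removed by exactly one derivative. Moreover $\xi(i)\neq\eta(i)$ for every~$i$, as the weight would otherwise vanish.

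Only $z$ and $w$ carry the variable~$x$, so $\xi(z)=w$ and $\xi(w)=z$. It follows that $\eta(z),\eta(w)\in\{L,R\}$. They are not both~$R$, because $g=y$. They are not both~$L$ either: the four forms $\omega(z,w)$, $\omega(w,z)$, $d\alpha$, $d\beta$ come from the three-dimensional quotient of~$\HH^2$ by dilations, so their product is zero. Hence $(\eta(z),\eta(w))$ is $(R,L)$ or $(L,R)$.

The factor~$y$ at~$z$ is removed by a constant vertex, which must send~$\partial_x$ to~$w$. All other constant vertices send $\partial_y$ to~$L$. Among them, $a$ send $\partial_x$ to~$z$ and $b$ send it to~$w$. By Lemma~\ref{lem: wedge}, integrating out the constant vertices gives $-h\,(\alpha-\half)^a(\beta-\half)^b$. Reordering the four remaining forms gives another sign~$-1$. Each of the two graphs has $n!/(a!\,b!)$ labellings, and the derivatives produce the factor $(a+1)!\,(b+2)!\,(a+b+1)!$.
\end{proof}

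\section{Reduction to cotangent integrals}\label{sec: cotangent}

We now integrate over $|z|$ and~$|w|$. This leaves a function of the two angles, one derivative of which has a simple closed form.

\subsection{The radial integrals}

For $\sigma\notin 2\Z$ and $u\in\R$ we put
$$G_\sigma(u)=\frac{\sin\pi\sigma}{2\pi(\cosh u-\cos\pi\sigma)}\,,\qquad E_\sigma(u)=\int_0^uG_\sigma\,,\qquad \Theta(\sigma,\delta)=\int_\R E_\sigma(u)^2\,G_\delta(u)\,du .$$
The function $G_\sigma$ is even, and its integral over~$\R$ is $1-\sigma$ for $0<\sigma<2$. The function $\Theta$ is bounded, and odd in~$\delta$. We use the coordinates
$$\sigma=\alpha+\beta,\qquad\delta=\alpha-\beta .$$

\begin{prop}\label{prop: Theta}
For every antisymmetric $Q\in\Q[\alpha,\beta]$ of degree at most $N-3$ we have
$$\int_{[0,1]^2}Q\,\Theta\;d\alpha\,d\beta\in K_N .$$
\end{prop}

\begin{proof}
Exchanging $z$ and $w$ shows that, for antisymmetric~$Q$, the two terms of $I(Q)$ are equal. In the first one we integrate along the orbits of the dilations. Only $\omega(z,1)$ varies along them, and its integral is $\alpha-1$. With~\eqref{eq: basic} we get
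$$I(Q)=\pm\int_0^1d\beta\int_{z\in\HH}(1-\alpha)\,Q\;d(h^2)\wedge\omega(w,z),\qquad w=e^{i\pi\beta}.$$

We apply Stokes's formula to the inner integral. Nothing comes from small arcs around $0$ and~$\infty$, nor from a small circle around~$w$, where $h$ vanishes. On the real axis we have $\omega(w,z)=-dh$. On each half-axis $\alpha$ is constant, and $h$ takes the values $\half$, $\half-\beta$, $-\half$ at $-\infty$, $0$, $+\infty$. So the boundary term lies in~$\Q[\beta]$, and
$$I(Q)\equiv\pm\int_0^1d\beta\int_{z\in\HH}\partial_\alpha\big((1-\alpha)Q\big)\,h^2\,d\alpha\wedge\omega(w,z)\pmod{\Q}.$$

Along the ray $z=e^{u+i\pi\alpha}$ one has $h=\frac\delta2-E_\sigma(u)$ and $\omega(w,z)=\half(G_\sigma-G_\delta)\,du$. Since $E_\sigma$ is odd, the integral of $h^2\omega(w,z)$ along the ray differs from $-\half\Theta$ by a polynomial with rational coefficients on each of the triangles $\alpha>\beta$ and $\alpha<\beta$. By Proposition~\ref{prop: two graphs}, the integral of $\partial_\alpha((1-\alpha)Q)\,\Theta$ over the square thus lies in~$K_N$. As $Q$ and $\Theta$ are antisymmetric, the same holds for
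$$\Big(\partial_\alpha\big((1-\alpha)Q\big)+\partial_\beta\big((1-\beta)Q\big)\Big)\,\Theta .$$
The operator applied here to~$Q$ multiplies $(1-\alpha)^i(1-\beta)^j$ by $-(i+j+2)$. It is therefore bijective on antisymmetric polynomials of degree at most $N-3$.
\end{proof}

\subsection{The derivative of $\Theta$}

We put $A=1-\alpha$ and $B=\beta$. The triangle $\alpha>\beta$ becomes
$$\Delta=\{A,B>0,\ A+B<1\},$$
and $1-\sigma=A-B$, $1-\delta=A+B$. We also put
$$c(t)=\cot\pi t,\qquad \nu(t)=\int_0^tv\,c(v)\,dv\quad(|t|<1),\qquad M(A,B)=\nu(A)-\nu(B)-\nu(A-B).$$
The function $\nu$ is odd, so $M$ is antisymmetric.

\begin{lem}\label{lem: derivative}
On $\Delta$ we have
$$\partial_\delta\Theta=-\tfrac14(A-B)^2+\half\big(c(A)-c(B)\big)M(A,B).$$
\end{lem}

\begin{proof}
Let $L_\delta(u)=\frac1{2\pi}\log(\cosh u-\cos\pi\delta)$. Then $\partial_\delta L_\delta=\pi G_\delta$ and $\partial_\delta G_\delta=-\pi\,\partial_u^2L_\delta$. An integration by parts gives
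$$\partial_\delta\Theta=-\tfrac14(1-\sigma)^2+2\pi\int_\R E_\sigma G_\sigma\,\partial_uL_\delta\,du .$$
Partial fractions in $\cosh u$ give the two identities
\begin{align*}
2\pi\,G_\sigma\,\partial_uL_\delta&=\half\big(c(A)-c(B)\big)\,\partial_u(L_\sigma-L_\delta),\\
2\pi\,G_\sigma G_\delta&=-\half\big(c(A)+c(B)\big)G_\sigma-\half\big(c(A)-c(B)\big)G_\delta .
\end{align*}
By the first one and another integration by parts, it is enough to show that
$$\int_\R G_\sigma(L_\delta-L_\sigma)\,du=M(A,B).$$
Both sides vanish when $A=0$ or $B=0$. By the second identity, the derivative of the left-hand side with respect to~$\delta$ is
$$-\tfrac14\big(c(A)+c(B)\big)(A-B)-\tfrac14\big(c(A)-c(B)\big)(A+B)=-\half\big(A\,c(A)-B\,c(B)\big).$$
This equals $\partial_\delta M$, because $\partial_\delta A=\partial_\delta B=-\half$.
\end{proof}

\subsection{Iterated integrals of the cotangent}

For a polynomial $g(t,A)$ divisible by $t(1-A)$, the integral
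$$C(g)=\int_{0<t<A<1}g(t,A)\,c(t)\,c(A)\,dt\,dA$$
converges absolutely.

\begin{defi}
For a polynomial $\Psi(A,B)$ we put
$$J(\Psi)=C\left(t\int_{A-t}^{1-t}\Psi(A,B)\,dB\right).$$
We call $\Psi$ \emph{admissible} if it has rational coefficients and $\Psi(A,B)=\Psi(B,A)=\Psi(1-A,1-B)$.
\end{defi}

\begin{prop}\label{prop: J}
If $\Psi$ is admissible of degree at most $N-2$, then $J(\Psi)\in K_N$.
\end{prop}

\begin{proof}
First, $c(A)M$ is integrable on~$\Delta$. Indeed $\nu'(t)=O(1/(1-|t|))$, so $\int_0^{1-A}|M|\,dB$ is $O(A\log(1/A))$ as $A\to0$ and $O(1-A)$ as $A\to 1$.

The polynomial $\Psi$ is even in~$\delta$, so Proposition~\ref{prop: Theta} applies to $Q=\partial_\delta\Psi$. The integral over the square is twice the integral over~$\Delta$, where $0<\delta<\min(\sigma,2-\sigma)$. At the two ends of this interval, $\Theta$ tends to $0$ and to $|1-\sigma|^3/12$. We integrate by parts in~$\delta$ and use Lemma~\ref{lem: derivative} and the symmetry $A\leftrightarrow B$. This gives
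$$\int_0^1c(A)\,m(A)\,dA\in K_N,\qquad\text{where}\quad m(A)=\int_0^{1-A}\Psi(A,B)\,M(A,B)\,dB .$$

On the other hand, an integration by parts in~$t$ gives $J(\Psi)=\int_0^1c(A)\,\widetilde m(A)\,dA$, where
$$\widetilde m(A)=\nu(A)\int_0^{1-A}\Psi(A,B)\,dB+\int_0^A\nu(t)\big(\Psi(A,1-t)-\Psi(A,A-t)\big)dt .$$
The difference of these two functions is
$$\widetilde m(A)-m(A)=\int_0^A\nu(t)\Psi(1-A,t)\,dt+\int_0^{1-A}\nu(t)\Psi(A,t)\,dt+\int_A^{1-A}\nu(A-B)\Psi(A,B)\,dB .$$
The involution $A\mapsto1-A$ exchanges the first two terms. It fixes the third, as one sees by substituting $B\mapsto 1-B$. Since it changes the sign of~$c(A)$, the integral of $c\,(\widetilde m-m)$ vanishes.
\end{proof}

\section{Generation of the double zeta values}\label{sec: double zeta}

We evaluate the integrals $J(\Psi)$ and show that they determine all normalized double zeta values of even weight.

\subsection{Generating series}

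We set $\zeta(1,l)=-\zeta(l,1)$ for $l\geq 2$. For even $k\geq 4$ we put
$$T_k=\frac{1}{(2\pi i)^k}\sum_{\substack{j+l=k\\ j,l\geq1}}\zeta(j,l)X^{j-1}Y^{l-1},\qquad
P_k=\frac{1}{(2\pi i)^k}\sum_{\substack{j+l=k\\ j,l\geq3\text{ odd}}}\zeta(j)\zeta(l)X^{j-1}Y^{l-1}.$$
The double shuffle relations and Euler's sum formula (see~\cite{gkz}) give, modulo $\Q[X,Y]$,
\begin{equation}\label{eq: double shuffle}
T_k(X,Y)+T_k(Y,X)\equiv P_k(X,Y)\equiv T_k(X+Y,Y)+T_k(X+Y,X).
\end{equation}
Let $\mathbf T=\sum_kT_k$ and $\mathbf P=\sum_kP_k$, and define
$$V(p,r)=(e^r-1)\,\mathbf P(p,r)-(e^{p+r}-1)\,\mathbf T(p+r,p).$$

\begin{lem}\label{lem: evaluation}
For $g\in t(1-A)\,\Q[t,A]$ we have $C(g)\equiv4\,\big(g(\partial_p,\partial_r)V\big)(0,0)$ modulo~$\Q$.
\end{lem}

\begin{proof}
Put $c_n(t)=2\sum_{m\leq n}\sin2\pi mt$. By the Riemann--Lebesgue lemma, we may replace $c(t)$ by $c_n(t)$ in~$C(g)$ and let $n$ tend to infinity. Write $s=p+r$ and
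$$x_m(p)=\frac{2p}{p^2+4\pi^2m^2}\,,\qquad y_m(p)=\frac{4\pi m}{p^2+4\pi^2m^2}\,,\qquad S_n(p)=\sum_{m\leq n}y_m(p).$$
We obtain the inner integral in~$C(g)$ by applying $g(\partial_p,\partial_r)$, at $p=r=0$, to
\begin{equation}\label{eq: inner}
e^{rA}\int_0^Ae^{pt}c_n(t)\,dt=e^{sA}\sum_{m\leq n}\big(x_m(p)\sin2\pi mA+y_m(p)(1-\cos2\pi mA)\big)-(e^{sA}-e^{rA})S_n(p).
\end{equation}

For the sum we use the identities
$$c(A)\sin2\pi mA=1+2\sideset{}{'}\sum_{l\leq m}\cos2\pi lA,\qquad c(A)(1-\cos2\pi mA)=2\sideset{}{'}\sum_{l\leq m}\sin2\pi lA,$$
where $l\geq1$ and the prime means that the term $l=m$ is halved. The last term of~\eqref{eq: inner} yields a polynomial in~$A$ that vanishes at $0$ and~$1$ and has coefficients $O(\log n)$. Integrating it against $c_n(A)$ instead of $c(A)$ causes an error $O(\log n/n)$. Hence $C(g)$ is the limit of $g(\partial_p,\partial_r)$ applied at the origin to
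\begin{multline*}
(e^s-1)\sum_{m\leq n}\bigg(\frac{x_m(p)}{s}+\sideset{}{'}\sum_{l\leq m}\big(x_m(p)x_l(s)-y_m(p)y_l(s)\big)\bigg)\\
+S_n(p)\big((e^s-1)S_n(s)-(e^r-1)S_n(r)\big).
\end{multline*}

Up to $o(1)$, each Taylor coefficient of this expression is a polynomial in $\sum_{m\leq n}1/m$. Since the limit exists, it is found by taking constant terms. This replaces the truncated sums $\zeta(1)$, $\zeta(1,1)$ and $\zeta(1,l)$ by $0$, $-\zeta(2)/2$ and $-\zeta(l,1)-\zeta(l+1)$. The terms $x_m(p)/s$ and the terms with $l=m$ contribute rational numbers. Expanding $x_m$ and~$y_m$, we see that modulo series with rational coefficients the sum over $l<m$ becomes $4\mathbf T(p,s)$, and $S_n(p)S_n(s)$ becomes $-4\mathbf P(p,s)$. We are left with
$$4(e^s-1)\big(\mathbf T(p,s)-\mathbf P(p,s)\big)+4(e^r-1)\,\mathbf P(p,r),$$
which is congruent to $4V$ by~\eqref{eq: double shuffle}.
\end{proof}

\subsection{A functional equation}

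We write $\partial_1,\partial_2$ for the derivatives with respect to the first and second argument, and we put $\partial=\partial_1+\partial_2$ and $\nabla=\partial_1-\partial_2$. To two polynomials $T$ and $P$ we attach
\begin{equation}\label{eq: R}
R(X,Y)=(X+Y)\big(T(X+Y,Y)-T(X,Y)\big)+XY\,(\partial_2P-\partial T)(X,Y).
\end{equation}

\begin{lem}\label{lem: functional}
Let $T$ and $P$ be homogeneous of even degree~$d\geq2$, with coefficients in a $\Q$-vector space. Assume that $P$ is even in each variable and divisible by $X^2Y^2$, and that $T$ and~$P$ satisfy~\eqref{eq: double shuffle} with equalities. Then $R$ is antisymmetric. If $R=0$, the following hold.
\begin{enumerate}
\item Writing $P=\sum p_{ij}X^iY^j$, we have
$\sum_{i+j=d}\big(2^{i+3}j+d(d-2)+(i-j)^2\big)\,p_{ij}=0$.
\item If $P=0$ then $T=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\eqref{eq: double shuffle}, each of the two summands of~\eqref{eq: R} is antisymmetric. Using the first relation of~\eqref{eq: double shuffle}, then the second, then the first again, we also get
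\begin{equation}\label{eq: reflection}
T(X+Y,Y)+T(X,-Y)=P(X,Y)+P(X+Y,Y)-P(X+Y,X).
\end{equation}

(1) Put $\rho=\frac d2P(1,1)$, so that $\partial_1P(1,1)=\partial_2P(1,1)=\partial T(1,1)=\rho$. The equation $\partial_2R(1,0)=0$ reads $\partial_2T(1,0)=0$. Differentiating $T(1,Y)+T(1,1-Y)=P(1-Y,Y)$ at $Y=0$ then gives $\partial_2T(1,1)=0$. Therefore
$$\nabla T(1,1)=\rho .$$
The equation $R(1,-1)=0$ reads $\partial T(1,-1)=-\rho$. Applying $\partial_Y-\partial_X$ to~\eqref{eq: reflection} at $(1,1)$ then gives
$$\partial_2T(2,1)=2\,\partial_2P(2,1)-\rho .$$
Finally, by homogeneity, the equation $\nabla R(1,1)=0$ reads
$$2\,\partial_2T(2,1)+(d+1)\nabla T(1,1)+\half\nabla^2P(1,1)=0 .$$
Together these give $8\,\partial_2P(2,1)+d(d-1)P(1,1)+\nabla^2P(1,1)=0$, which is the claim.

(2) By~\eqref{eq: reflection}, the equation $R=0$ becomes
$$(X+Y)\big(T(X,Y)+T(X,-Y)\big)+XY\,\partial T(X,Y)=0 .$$
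If $zX^{d-j}Y^j$ were the non-zero term of~$T$ with the smallest~$j$, the coefficient of $X^{d+1-j}Y^j$ on the left would be $(1+(-1)^j+j)\,z\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: generation}}

We prove by induction on the even integer $k$, with $4\leq k\leq N$, that $T_k$ and $P_k$ have coefficients in~$K_N$. We compute with coefficients in the $\Q$-vector space $\R/K_N$. Let $T$ and $P$ be the images of $T_k$ and~$P_k$. By induction the terms of lower weight vanish, so that with $s=p+r$,
$$V=\big(r+\half r^2\big)P(p,r)-\big(s+\half s^2\big)T(s,p)+(\text{terms of degree}>k).$$

Consider the generating series $\Psi_{X,Y}=e^{X(A-1/2)-Y(B-1/2)}$. We have
$$t\int_{A-t}^{1-t}\Psi_{X,Y}\,dB=\frac{t\,e^{Yt}}{Y}\Big(e^{(Y-X)/2}e^{(X-Y)A}-e^{-(X+Y)/2}e^{XA}\Big),$$
and Lemma~\ref{lem: evaluation}, applied to each Taylor coefficient, gives
$$\tfrac14\,Y\,J(\Psi_{X,Y})=e^{(Y-X)/2}\,\partial_1V(Y,X-Y)-e^{-(X+Y)/2}\,\partial_1V(Y,X).$$
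The parts of degree $k-1$ of the two products on the right are, respectively,
$$-\half(X+Y)\,T(X,Y)-\half XY\,\partial T(X,Y)\quad\text{and}\quad-\half(X+Y)\,T(X+Y,Y)-\half XY\,\partial_2P(X,Y).$$
So the part of degree $k-2$ of $J(\Psi_{X,Y})$ is $2R(X,Y)/Y$.

The coefficients of $\Psi_{X,Y}+\Psi_{Y,X}$ in the even degree $k-2$ are admissible polynomials of degree at most $N-2$. By Proposition~\ref{prop: J} we get $X\,R(X,Y)+Y\,R(Y,X)=0$. Since $R$ is antisymmetric, this means that $R=0$.

Put $z_j=\zeta(j)/\pi^j$. If $j,l\geq5$ are odd with $j+l=k$, then
$$z_jz_l=\frac{(z_3z_j)(z_3z_l)}{z_3^2}$$
lies in the field~$K_N$ by induction. Thus the only coefficients of~$P$ that can be non-zero are those of $X^2Y^{k-4}$ and $X^{k-4}Y^2$, for $k\geq 6$, and they are equal. The integers in Lemma~\ref{lem: functional}~(1) are positive, so $P=0$. Lemma~\ref{lem: functional}~(2) then gives $T=0$. \qed

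\section{The degree of the field of double zeta values}\label{sec: degree}

We prove Theorem~\ref{thm: degree}. The input from transcendence theory is the following explicit form of Feldman's measure for~$\pi$.

\begin{thm}[{Nesterenko--Waldschmidt~\cite[Theorem 2]{nw}}]\label{thm: measure}
Let $S\in\Z[X]$ be non-zero, of degree at most~$d$, with the sum of the absolute values of its coefficients at most $L$, where $L\geq 3$. Then
$$\log|S(\pi)|\geq-2\cdot10^6\,d\,(\log L+d\log d)(1+\log d).$$
\end{thm}

We fix a large~$N$ and may assume that $F_N$ is a number field. Let $F=F_N(i,\zeta(3)/\pi^3)$. Its degree~$D$ is at most $4[F_N:\Q]$, since $F_N$ contains the coefficients of $P_k$ for even $k\leq N$. For the same reason, $F$ contains $\zeta(j)/\pi^j$ for $2\leq j\leq N-3$. By a theorem of Euler (see~\cite{gkz}), a double zeta value of odd weight~$k$ is a rational combination of $\zeta(k)$ and the products $\zeta(j)\zeta(k-j)$. So $F$ contains all normalized double zeta values of weight at most $N-3$.

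We put $s=\lfloor N/6\rfloor$. The integer $n$ below is sufficiently large in terms of~$N$, and all implied constants are absolute.

\subsection{Integrals on a vertical line}

Let $\zeta_p(t)=\sum_{m\geq0}(t+m)^{-p}$ be the Hurwitz zeta function, and let $\tau=i\cot\pi t$. On the line $t=\half+iu$ we have $\bar t=1-t$ and $\tau=\tanh\pi u$. We fix one of the weights
$$W=\tau^l(1-\tau^2)\qquad(0\leq l\leq2s-2)$$
and put
$$\langle G\rangle=\frac1{2\pi i}\int_{\Re t=1/2}G(t)\,W(t)\,dt .$$
The function $W$ has period~$1$ and is $O(e^{-2\pi|u|})$ on the line. At every integer~$m$ it has a Laurent expansion in $\pi(t-m)$ with coefficients in~$\Q(i)$, with a pole of order at most~$2s$. Its residue is zero, because $W\,dt$ is the differential of a polynomial in~$\tau$. Let $\mathcal F$ be the set of functions
$$1,\qquad\zeta_p(t),\qquad\zeta_q(1-t),\qquad\zeta_p(t)\,\zeta_q(1-t)\qquad(2\leq p,q\leq s+1).$$

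\begin{lem}\label{lem: constants}
The following numbers belong to $\sum_{|e|=O(s)}F\pi^e$:
\begin{enumerate}
\item the coefficients of the polar part of $\Phi(t+1)W(t)$ at $t=0$, for $\Phi\in\mathcal F$;
\item the integrals $\langle t^{-j}\Phi\rangle$ for $1\leq j\leq2s+2$, where $\Phi\in\mathcal F$ has at most one factor.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from the expansions at $t=0$ of $W$, of $\zeta_p(1+t)$ and of $\zeta_q(-t)=(-t)^{-q}+\zeta_q(1-t)$. Only zeta values of weight at most $4s+2$ occur.

For the second, we move the line of integration to $+\infty$ if $\Phi$ is $1$ or $\zeta_p(t)$, and to $-\infty$ if $\Phi=\zeta_q(1-t)$. The integral over the distant line tends to zero. A residue at $t=0$ is treated as in~(1). The other residues add up to $\Q(i)$-linear combinations of the series
$$\sum_{m\geq1}\frac1{m^{j'}}\quad(j'\geq2),\qquad\sum_{m\geq1}\frac{\zeta_{p'}(m)}{m^{j'}}=\zeta(p',j')+\zeta(p'+j'),\qquad\sum_{m\geq1}\frac{\zeta_{q'}(m+1)}{m^{j'}}=\zeta(q',j'),$$
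multiplied by powers $\pi^{-e}$ with $e\leq2s$. Their weights are at most $5s+3\leq N-3$.
\end{proof}

\subsection{Denominators}

Let $\Lambda$ be the group of polynomials of degree at most~$2n$ that take integer values on~$\Z$. It is generated by the binomial polynomials. We put
$$\|Q\|=\max_{|t|=3n}|Q(t)|,\qquad d_n=\gcd\big((2n)!,\ \lcm(1,\ldots,2n)^{4s}\big).$$
The estimates of Chebyshev and Mertens, with $\ell$ running over the primes, give
\begin{equation}\label{eq: denominator}
\log d_n\leq\sum_{\ell\leq n/s}4s\log(2n)+\sum_{n/s<\ell\leq2n}\frac{2n\log\ell}{\ell-1}=O(n\log s).
\end{equation}

\begin{prop}\label{prop: linear forms}
There is an integer $q_0\geq1$, independent of~$n$, with the following property. For $\Phi\in\mathcal F$ and $Q\in\Lambda$ of degree less than~$2n$, we have
$$q_0\,d_n^3\,\langle Q\Phi\rangle=\sum_{|e|=O(s)}a_e\pi^e,$$
where the $a_e$ are algebraic integers of~$F$ all of whose conjugates are bounded by $\|Q\|\,e^{O(n\log s)}$.
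\end{prop}

\begin{proof}
We use two operations on polynomials. The first is summation. Write $Q=\sum_mq_m\binom tm$, where the $q_m$ are integers with $|q_m|\leq2^m\|Q\|$. Then $\widetilde Q=\sum_mq_m\binom{t+1}{m+1}$ lies in~$\Lambda$ and satisfies
$$\widetilde Q(t)-\widetilde Q(t-1)=Q(t),\qquad\|\widetilde Q\|\leq e^{O(n)}\|Q\| .$$

The second is the operator $\theta Q=(Q(t)-Q(0))/t$, which does not increase the norm. We claim that $d_n\theta^j\Lambda\subset\Lambda$ for $j\leq4s$. Indeed, $\theta\binom tm=\frac1m\binom{t-1}{m-1}$ shows that $\lcm(1,\ldots,2n)\,\theta\Lambda\subset\Lambda$. On the other hand $(2n)!\,\Lambda\subset\Z[t]$, and $\theta$ preserves~$\Z[t]$. The claim follows. In particular $d_n$ clears the denominators of the Taylor coefficients $\gamma_j=(\theta^j\widetilde Q)(0)$ for $j\leq 4s$.

Shifting the line of integration by~$1$ gives
\begin{equation}\label{eq: shift}
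\langle Q\Phi\rangle=\big\langle\widetilde Q(t)\,\big(\Phi(t)-\Phi(t+1)\big)\big\rangle+\Res_{t=0}\big(\widetilde Q(t)\,\Phi(t+1)\,W(t)\big).
\end{equation}
The residue is a combination of the numbers of Lemma~\ref{lem: constants}~(1), with coefficients $\gamma_j$ for $j\leq 3s$. Moreover
$$\zeta_p(t+1)=\zeta_p(t)-t^{-p},\qquad\zeta_q(-t)=\zeta_q(1-t)+(-t)^{-q}.$$
So $\Phi(t)-\Phi(t+1)$ is a sum of at most three terms $\pm t^{-j}\Phi'$, where $j\leq2s+2$ and $\Phi'\in\mathcal F$ has fewer factors than~$\Phi$. In each of them we write
$$t^{-j}\widetilde Q=\theta^j\widetilde Q+\sum_{m<j}\gamma_m\,t^{m-j}.$$
The sum contributes numbers of Lemma~\ref{lem: constants}~(2). To the polynomial $d_n\theta^j\widetilde Q\in\Lambda$ and the function~$\Phi'$ we apply~\eqref{eq: shift} again. The process stops after at most three applications, since the first term of~\eqref{eq: shift} vanishes for $\Phi=1$.

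Thus $d_n^3\langle Q\Phi\rangle$ is a combination of the finitely many numbers of Lemma~\ref{lem: constants}, with integer coefficients bounded by $d_n^3\,e^{O(n)}\|Q\|$. These numbers do not depend on~$n$. We fix an expression of each of them in $\sum F\pi^e$ and let $q_0$ be a common denominator, for all the weights~$W$ at once. The bound follows from~\eqref{eq: denominator}.
\end{proof}

\subsection{A small function}

We consider the $s^3n$ functions
\begin{equation}\label{eq: basis}
\pi^e\binom tm\,\tau^l\,\zeta_p(t)\qquad(0\leq e,l<s,\quad0\leq m<n,\quad2\leq p\leq s+1).
\end{equation}

\begin{lem}\label{lem: independence}
The functions~\eqref{eq: basis} are linearly independent over~$\Q$.
\end{lem}

\begin{proof}
Since $\pi$ is transcendental, it is enough to show that a relation $\sum_pS_p(t,\tau)\zeta_p(t)=0$ with complex polynomials~$S_p$ is trivial. Fix $t_0\notin\Z$ and let $\tau_0=\tau(t_0)$. The function $\sum_pS_p(t,\tau_0)\zeta_p(t)$ is holomorphic of polynomial growth for $\Re t>1$, and it vanishes on $t_0+\Z$. These zeros violate the Blaschke condition for the half-plane, so the function is zero. If some $S_p(t,\tau_0)$ were non-zero, the largest such~$p$ would produce poles at all sufficiently negative integers. Hence $S_p(t,\tau_0)=0$ for all~$p$ and for infinitely many~$\tau_0$.
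\end{proof}

\begin{prop}\label{prop: small}
There is an absolute constant $\varepsilon>0$ with the following property. With $U=\varepsilon\,n\,s^{3/2}/\sqrt{\log s}$, some non-zero combination~$f$ of the functions~\eqref{eq: basis}, with integer coefficients bounded by~$e^n$, satisfies
$$0<\frac1{2\pi}\int_\R\big|f(\half+iu)\big|^2\,\frac{du}{\cosh^2\pi u}\leq e^{-U}.$$
\end{prop}

\begin{proof}
Since $s$ is large, so is $U/n$. Let $f$ be any combination with coefficients bounded by~$e^n$, viewed as a function of the complex variable~$u$. We use the bound $|\binom tm|\leq2^{|t|+m}$ in two ranges.
\begin{enumerate}[--]
\item The function $\cosh^{2s}(\pi u)\,f$ is entire, and it is bounded by $e^{O(U)}$ on the disc $|u|\leq2U/s$. On the real axis it dominates~$f$ in absolute value.
\item The set $U/s\leq|u|\leq U$ of real numbers is covered by $O(\log s)$ intervals $|u-u_j|\leq|u_j|/4$ with centres in this set. On the disc $|u-u_j|\leq|u_j|/2$ we have $|\Re u|\geq1$. There $\tau$ and $\zeta_p(t)$ are holomorphic and $O(1)$, so $f$ is holomorphic and bounded by~$e^{O(U)}$.
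\end{enumerate}

We thus have $O(\log s)$ holomorphic functions, linear in~$f$, each bounded by $e^{O(U)}$ on a disc. We rescale the discs to radius~$1$. By Cauchy's inequalities, such a function is at most $e^{-U}$ on the disc of radius~$\half$ as soon as its first $O(U)$ Taylor coefficients are at most $e^{-U}/4$. This imposes conditions on $O(U\log s)$ real linear forms in~$f$, each with values bounded by~$e^{O(U)}$. Their joint range is covered by $e^{O(U^2\log s)}$ boxes of side $e^{-U}/8$.

There are at least $e^{s^3n^2}$ combinations with integer coefficients in $[0,e^n]$, and $U^2\log s=\varepsilon^2s^3n^2$. If $\varepsilon$ is small, two of them fall in the same box. Their difference~$f$ is non-zero by Lemma~\ref{lem: independence}, and $|f|\leq e^{-U}$ for real $|u|\leq U$. For real $|u|>U$ we have $|f|\leq e^{O(n)}2^{|u|}$, while $\cosh^{-2}\pi u\leq4e^{-2\pi|u|}$. The integral is therefore at most $e^{-2U}+e^{O(n)-4U}\leq e^{-U}$.
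\end{proof}

\subsection{Proof of Theorem~\ref{thm: degree}}

Let $\mathcal I$ be the integral of Proposition~\ref{prop: small}. On the line of integration, $\tau$ is real, $\bar t=1-t$ and $\cosh^{-2}\pi u=1-\tau^2$. Expanding $|f|^2$, we write $\mathcal I$ as a combination of the numbers
$$\pi^{e+e'}\left\langle\binom tm\binom{1-t}{m'}\zeta_p(t)\,\zeta_{p'}(1-t)\right\rangle,$$
taken with the weights $W=\tau^{l+l'}(1-\tau^2)$, with integer coefficients bounded by~$e^{2n}$. By Proposition~\ref{prop: linear forms}, there is an integer $e_0=O(s)$ such that
$$q_0\,d_n^3\,\pi^{e_0}\,\mathcal I=S_0(\pi),$$
where $S_0$ is a polynomial of degree~$O(s)$. Its coefficients are integers of~$F$ with all conjugates bounded by $e^{O(n\log s)}$. It is non-zero because $\mathcal I>0$.

Let $S\in\Z[X]$ be the product of the images of~$S_0$ under the $D$ embeddings of~$F$. It is non-zero, its degree is $O(Ds)$, its coefficients are bounded by $e^{O(Dn\log s)}$, and
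$$\log|S(\pi)|\leq-U+O(Dn\log s).$$
For large~$n$, Theorem~\ref{thm: measure} gives $U=O\big(D^2\,n\,s\,\log s\,\log(Ds)\big)$. Dividing by~$n$ we obtain
$$\frac{s^{1/2}}{(\log s)^{3/2}}=O\big(D^2\log(Ds)\big).$$
If $D\geq s$ there is nothing to prove. Otherwise $\log(Ds)\leq2\log s$, and so $s^{1/4}(\log s)^{-5/4}=O(D)$. Since $s=\lfloor N/6\rfloor$ and $D\leq4[F_N:\Q]$, the theorem follows. \qed

\end{document}
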